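# A (5/3+ε)-Approximation for Two-Dimensional Geometric Knapsack in Near-Linear Time and Dynamically

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the two-dimensional geometric knapsack problem, we want to pack a most profitable subset of $n$ given rectangles into a box. The best published polynomial-time algorithm has approximation ratio $13/7+\epsilon$. In near-linear time only $2+\epsilon$ is known, and it was open whether this can be improved at all.

We give a deterministic $(5/3+\epsilon)$-approximation algorithm that runs in near-linear time. Its ratio improves to $4/3+O(\epsilon)$ if no single item is worth more than an $\epsilon$-fraction of the optimum. Without rotations, the ratio $4/3+\epsilon$ was previously reached only in pseudo-polynomial or quasi-polynomial time. Our algorithm is fully dynamic, with polylogarithmic worst-case update and query times, and each query may specify its own knapsack. No data structure of this kind has a ratio below $4/3$, unless 3SUM can be solved in almost linear time.

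The main ingredients are a structural theorem for packings that we call *frames*, and a method that optimizes over frames in polylogarithmic time, although they cannot be described by constantly many boxes.

## 1 Introduction

An instance of two-dimensional geometric knapsack consists of a $W\times H$ knapsack and $n$ rectangular items. Item $i$ has width $w_i$, height $h_i$ and profit $p_i$. All numbers are positive integers, and all side lengths are at most $N$. We want to place a subset of the items inside the knapsack, axis-parallel and without overlap, with maximum total profit $\mathrm{OPT}$. Items may not be rotated unless we say so. We write $p_{\max}$ for the largest profit of an item that fits into the knapsack.

Two goals have guided the work on this problem: a small approximation ratio and a small running time. Jansen and Zhang [11] obtained the ratio $2+\epsilon$. Gálvez, Grandoni, Ingala, Heydrich, Khan and Wiese [7] improved it to $17/9+\epsilon$, and to $558/325+\epsilon$ for unit profits. Recently, Kar, Khan and Wiese [13] reached $13/7+\epsilon$. In all these algorithms, the exponent of $n$ grows with $1/\epsilon$. For approximation schemes this is unavoidable under the $k$-SUM conjecture [13].

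Buchem, Deuker and Wiese [4] asked which ratios are possible in near-linear time, and with polylogarithmic update time. They achieved $2+\epsilon$ and left it open whether any ratio below 2 is possible. There is a concrete obstacle. Their algorithm packs items greedily into constantly many boxes, and such packings cannot beat the ratio 2 [7]. The polynomial-time algorithms that do beat it also fill an L-shaped region, and the dynamic program for that region is far too slow.

### 1.1 Our contribution

For every constant $\epsilon>0$, we compute a packing with profit at least

$$\max\Big\{\tfrac35\,\mathrm{OPT},\ \ \tfrac34\,\mathrm{OPT}-\tfrac54\,p_{\max}\Big\}-\epsilon\,\mathrm{OPT} \tag{1}$$

in time $n(\log n)^{O_\epsilon(1)}+(\log nN)^{O_\epsilon(1)}$ (Theorem 9). This answers the question of [4]. It also improves the best published ratios for polynomial time, for general and for unit profits.

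| Source | Ratio (up to $O(\epsilon)$) | Time |
|---|---|---|
| [13] | $13/7\approx1.857$ | polynomial |
| [7], unit profits | $558/325\approx1.717$ | polynomial |
| [8] | $4/3$ | $(nN)^{O_\epsilon(1)}$ |
| [4] | $2$ | near-linear, dynamic |
| **This paper** | $5/3$ | near-linear, dynamic |
| **This paper**, $p_{\max}\le\epsilon\,\mathrm{OPT}$ | $4/3$ | near-linear, dynamic |
| **This paper**, unit profits | $4/3$ | polynomial |

Our dynamic algorithm has the guarantee (1), with polylogarithmic update and query times (Theorem 10). The knapsack is part of the query. In this model, a ratio below $4/3$ would give an almost linear-time algorithm for 3SUM (Theorem 12). Under that assumption, the best possible ratio in this model therefore lies between $4/3$ and $5/3$. We do not determine it exactly.

As a by-product, we obtain a near-linear-time asymptotic approximation scheme for unit profits with rotations (Theorem 11). We do not improve the weighted case with rotations.

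Our time bounds are weaker than those of [4] in two respects: they contain a term that is polynomial in $\log N$, and the exponent in our update time depends on $\epsilon$.

### 1.2 Techniques

A frame consists of *posts* that hang from the top of the knapsack, *beams* that are stacked at the bottom, and a rectangular *core* that has some unused height. Frames are a variant of the L&C-packings of [7]. Our analysis builds on two ideas from that paper: deleting the items that cross a strip, and turning a ring of items into an L.

The new step is to keep all tall items of one *half* of the knapsack as posts. Every wide item that could interfere with them then crosses one vertical line, and every narrow item near the top or bottom fits into the core. This preserves three quarters of the profit, apart from at most five items. Mixing in three other kinds of frames handles these items and gives the factor $3/5$. We do not need a corridor decomposition.

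The algorithmic difficulty is that the widths of the posts cannot be rounded, and the same holds for the heights of the beams. We refine the delete-and-shift argument of [7] so that, at any time, only a stack of constantly many posts needs exact widths. We find these posts by a binary search in the spirit of indirect guessing [10, 4]. The total height of the beams is never rounded, because it is the quantity that our dynamic program minimizes. The stack discipline keeps the number of states polylogarithmic.

### 1.3 Other related work

There is a quasi-polynomial time approximation scheme for quasi-polynomially bounded inputs [1]. There is a PTAS if one side of the knapsack may be slightly enlarged [12]. The problem is W[1]-hard when parameterized by the number of packed items [9]. With rotations, Kar, Khan and Wiese [13] give a PTAS for unit profits and a $(1.497+\epsilon)$-approximation in general. For squares and hypercubes, a near-linear-time approximation scheme is known [4].

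## 2 Algorithms for rectangles

We assume that $\epsilon$ is small and that $m:=1/\epsilon$ is an integer. *Polylogarithmic* means $(\log nN)^{O_\epsilon(1)}$. Arithmetic operations take constant time. Items have distinct identifiers in $[n]$, which break all ties. For a set $S$ of items, $w(S)$, $h(S)$ and $p(S)$ denote its total width, height and profit.

As in [4], we access the items only through range queries. We add a deterministic form of color coding [3]. A *range* is a set of items described by a constant number of conditions on their color, profit, width and height, where the last three are compared with given thresholds.

**Lemma 1.** For every constant $s$, there is a family of $(\log n)^{O_s(1)}$ two-colorings of $[n]$ such that every coloring of at most $s$ identifiers extends to a member of the family. There is also a data structure that supports the following in worst-case time $(\log n)^{O_s(1)}$:

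- insert or delete an item;
- given a coloring and a range, return its cardinality, its total width or height, or its $j$-th item by width, height or profit.

The proof is in Appendix B.

### 2.1 Frames

Let $\prec$ order the items by decreasing height. For item sets $V$ and $B$, define

$$X(v):=w(\{u\in V:u\preceq v\}),\qquad Y(x):=h(\{b\in B: w_b>W-x\}).$$

**Definition 2 (Frame).** A *$\delta$-frame* consists of disjoint sets $V$ (posts), $B$ (beams) and $C$ (core) of items that individually fit into the knapsack, such that:

- **(F1)** $w(V)\le W$, $h(B)\le H$, and $h_v+Y(X(v))\le H$ for all $v\in V$.
- **(F2)** Every post is taller than $\delta H$, and every beam is wider than $\delta W$.
- **(F3)** If $C\neq\emptyset$, then every post is taller than $(1-\delta)H$, and $C$ can be packed into a rectangle of width $W-w(V)$ and height $(1-\delta)H-h(B)$.

A *transposed* frame is defined in the same way with the two axes exchanged.

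To pack a frame, hang the posts from the top, from left to right in the order $\prec$. Stack the beams in the bottom right corner, widest first. By (F1), posts and beams do not overlap. The core goes to the right of the posts and above the beams.

**Lemma 3.** For some $\delta\in\{100^{-j}/2: j\in[m]\}$, there is a $\delta$-frame or a transposed $\delta$-frame with profit at least $\max\{\frac35\mathrm{OPT},\frac34\mathrm{OPT}-\frac54p_{\max}\}-3\epsilon\,\mathrm{OPT}$.

*Proof.* Scale an optimal packing so that the knapsack is the unit square. For $j\in[m]$, let $\beta=100^{-j}$ and $\mu=\beta/100$. For each side of the square, its *band* is the set of points whose distance from that side lies in $(\mu,\beta)$.

Call an item *bad* for $j$ if one of its edges lies in a band parallel to that edge. Each item is bad for at most four values of $j$. Fix $j$ such that the bad items have profit at most $4\epsilon\,\mathrm{OPT}$, delete them, and set $\delta=\beta/2$. Now each item either *crosses* a given band, meaning that it spans the band's whole thickness, or avoids it.

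For an item $i$, let $a_i\in\{0,\frac12,1\}$ be the fraction of the two vertical bands that it crosses. Define $b_i$ likewise for the two horizontal bands. The item is *wide* if $a_i=1$ and *tall* if $b_i=1$. It is *flat* if it lies within distance $\mu$ of the top side or of the bottom side.

We describe four random frames. All choices in them are uniform and independent.

**Half frames.** Choose a horizontal band, and choose the left or the right half of the knapsack.

- $V$ consists of the tall items contained in the chosen half.
- $B$ consists of the flat items wider than $1/2$.
- $C$ consists of the other flat items, and of all non-flat items that avoid the chosen band.

Suppose that the left half is chosen; the other case is symmetric. Let $v\in V$. The posts $u\preceq v$ lie side by side. So one of them, say $u$, has its right edge at a coordinate $r$ with $X(v)\le r\le 1/2$. A beam wider than $1-X(v)$ starts to the left of $r$ and ends to the right of $1/2$. Thus a vertical line slightly left of $r$ meets $u$ and all these beams. Hence $h_v+Y(X(v))\le h_u+Y(X(v))\le1$. All beams cross the vertical midline, so $h(B)\le2\mu$. This proves (F1), and (F2) is clear.

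For (F3), note that posts have height at least $1-2\mu>1-\delta$. The $x$-projection of a non-flat item of $C$ is disjoint from those of the posts. Cutting out the latter, we pack the non-flat items of $C$ into a rectangle of width $1-w(V)\ge1/2$ and height $1-\beta$.

The flat items of $C$ have total area at most $2\mu$ and heights at most $\mu$. Next-Fit-Decreasing-Height (NFDH) packs items into a strip using a height of at most twice their area divided by the strip width, plus the largest item height [5]. Here this is at most $9\mu$. Since $1-\beta+9\mu+2\mu\le1-\delta$, (F3) holds.

Let $s_i$ be the probability that item $i$ is *not* in the half frame. Then $s_i=1$ if $i$ is tall and crosses the vertical midline, $s_i=1/2$ for all other items with $b_i>0$, and $s_i=0$ otherwise. Define $s_i'$ in the same way for transposed half frames.

**Strip frames.** Choose a vertical band and delete the items that cross it. The rest fits into width $1-\beta+\mu\le1-\delta$. So it is the core of a transposed frame without posts and beams. Item $i$ is lost with probability $a_i$.

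**Corner frames.** Choose a horizontal and a vertical band. Suppose that the horizontal one is the top band; the other case is symmetric. Let $V$ be the items that cross the top band. Let $B$ be the items that cross the vertical band and lie below the top band. Let $C=\emptyset$.

Clearly $w(V)\le1$, $h(B)\le1$, and (F2) holds. Let $v\in V$. The posts $u\preceq v$ have disjoint $x$-projections of total length $X(v)$. So a beam wider than $1-X(v)$ lies below one of them, and hence below height $1-h_v$. The beams have disjoint $y$-projections, so $Y(X(v))\le1-h_v$. This proves (F1).

Let $\ell_i$ be the probability that item $i$ is lost. Then $\ell_i=1-a_i/2$ if $i$ is flat, and $\ell_i=(1-a_i)(1-b_i)$ otherwise.

**Center frames.** These exist only if some item $c$ is both tall and wide. Choose a horizontal and a vertical band. Let $V=\{c\}$, and let $B$ be the other items that cross the vertical band. Let $C$ be the items that avoid the horizontal band and whose $x$-projection is disjoint from that of $c$. Then $h(B)\le1-h_c\le2\mu$, and $C$ fits into a rectangle of size $(1-w_c)\times(1-\beta+\mu)$. Thus (F1)–(F3) hold.

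**The first bound.** Take a half frame or a transposed half frame, each with probability $1/2$. Item $i$ is lost with probability $(s_i+s_i')/2$.

Mark five points: the center of the knapsack, and one point in each of the four crossings of bands. If $s_i$ and $s_i'$ are both positive, then $i$ contains a marked crossing point. If one of them is 1, then $i$ contains the center. If both are 1, then $i$ contains all five points. Checking these cases, an item with $d$ marked points in its interior is lost with probability at most $(1+d)/4$. So the expected profit is at least $\frac34(1-4\epsilon)\mathrm{OPT}-\frac54p_{\max}$.

**The second bound.** We give a distribution that keeps every item with probability at least $3/5$.

Suppose first that no item is both tall and wide. A tall item that crosses the vertical midline contains the center, and so does a wide item that crosses the horizontal midline. They cannot both exist. After transposing if necessary, we may therefore assume $s_i\le1/2$ for all $i$.

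Take a half frame with probability $2/5$, a strip frame with probability $1/5$, and a corner frame with probability $2/5$. Item $i$ is lost with probability $\frac25(s_i+a_i/2+\ell_i)$. The bracket is at most 1 in every case:

| Item | $s_i$ | $\ell_i$ | $s_i+a_i/2+\ell_i$ |
|---|---|---|---|
| flat | $0$ | $1-a_i/2$ | $1$ |
| not flat, $b_i=0$ | $0$ | $1-a_i$ | $1-a_i/2$ |
| $b_i=1/2$ | $1/2$ | $(1-a_i)/2$ | $1$ |
| $b_i=1$ | $1/2$ | $0$ | $(1+a_i)/2$ |

Now suppose that an item $c$ is tall and wide. Take a half frame with probability $2/5$ and a center frame with probability $3/5$, in both cases transposed with probability $1/2$. Then $c$ is kept with probability $3/5$.

Consider an item $i\ne c$. By symmetry, assume that its $x$-projection is disjoint from that of $c$. Then $s_i'=0$ and $s_i\le1/2$. Moreover, $i$ is in the core of a center frame with probability $1-b_i$, and it is a beam of a transposed center frame with probability $b_i$. So it is kept with probability at least $\frac25\cdot\frac34+\frac35\cdot\frac12=\frac35$. ∎

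### 2.2 Computing a packing

Let $(V,B,C)$ be the frame from Lemma 3. We compute a packing with profit $p(V\cup B\cup C)-O(\epsilon)\mathrm{OPT}$ in polylogarithmic time. To *guess* a quantity means to try all its possible values and keep the best result.

#### 2.2.1 Guessing basic quantities

We guess $\delta$ and whether the frame is transposed. By symmetry, assume that it is not. We guess $P=2^jp_{\max}$ with $\mathrm{OPT}\le P<2\,\mathrm{OPT}$.

We ignore items that do not fit into the knapsack and items with profit below $\epsilon p_{\max}/n$. We round the other profits down to powers of $1+\epsilon$. This costs $O(\epsilon)\mathrm{OPT}$ and leaves $\kappa=O_\epsilon(\log n)$ *profit classes*. A frame remains a frame when items are removed from it.

Next we separate the posts from the other items. Guess $\theta$, where $\theta=\delta$ if $C=\emptyset$ and $\theta=1-\delta$ otherwise. Fewer than $1/\delta$ posts are wider than $\delta W$, and fewer than $1/\delta$ beams are taller than $\theta H$. Guess a coloring from Lemma 1 that makes these posts red and these beams blue. Let

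$$\mathcal V:=\{i:\ h_i>\theta H,\text{ and } w_i\le\delta W\text{ or } i\text{ is red}\}.$$

By (F2) and (F3), the set $\mathcal V$ contains all posts, no beam and no core item.

The *rank* of an item is $\lfloor\log_2w_i\rfloor$. Split each interval $[2^\rho,2^{\rho+1})$ into $32m$ equal parts. A *post class* consists of the items of $\mathcal V$ that share the profit class and the part containing their width. Put $\gamma:=1/(8m)$. Within a post class, all ranks agree and widths differ by a factor of at most $1+\gamma/4$.

Let $\Lambda:=m^m$. We list each post class by increasing height, that is, in the reverse of $\prec$, and cut the list into *groups*, as in linear grouping [6].

- Each of the first $m^2\Lambda$ items is a group by itself, called a *singleton*.
- After that, a group that starts after position $c$ has $\lfloor\epsilon c\rfloor\ge m\Lambda$ items and is called a *bundle*. An incomplete last bundle is not used as a group.

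A group has the total width and profit of its items. It has the height, and the position in $\prec$, of its tallest item. The total number $G$ of groups is polylogarithmic, and Lemma 1 provides all these data.

**Lemma 4.** Remove at most $m$ singletons from a post class, and let $S$ be a set of remaining items. Then we can choose remaining groups with at least $|S|/(1+4\epsilon)$ items in total, and an injection $\varphi$ from these items into $S$, such that $\varphi(u)$ is never later in $\prec$ than the group of $u$.

*Proof.* Let $g_1\le g_2\le\dots$ be the sizes of the remaining groups, continued as if the list were infinite. Let $c_j=g_1+\dots+g_j$. Then $g_{j+1}=1$ or $g_{j+1}\le2\epsilon c_j$.

Assume $S\ne\emptyset$, and let $J$ be maximal with $c_J+g_J-1\le|S|$. Choose the first $J$ groups. Map the $r$-th remaining item to the $(r+g_J-1)$-th item of $S$ in the list. This item does not come before the end of the group of the $r$-th item, as required. By the maximality of $J$, we have $|S|\le c_J+2(g_{J+1}-1)\le(1+4\epsilon)c_J$. ∎

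Finally, we fix the parameters

$$M:=G+2m(\lfloor\log_2W\rfloor+1)+1,\qquad \eta:=\frac{\gamma}{8M},\qquad \nu:=\frac{\epsilon P}{M(\kappa+1)}.$$

We will count profit in integer multiples of $\nu$, which we call *values*. Only values up to $2P/\nu$ are needed, so there are polylogarithmically many.

#### 2.2.2 Packing the core and the beams

The unused height in (F3) lets us treat the core with known tools. We prove the following lemma in Appendix A.

**Lemma 5.** Let $\delta>0$ be a constant. Given a range $U$ and an $a\times b$ rectangle, we can compute in polylogarithmic time an implicit packing of items of $U$ into this rectangle. Its profit is at least $(1-O(\epsilon))p(C')$ for every $C'\subseteq U$ that can be packed into $a\times(1-\delta)b$. The same holds if rotations are allowed.

For $0\le x\le x'\le W$, the *window* $(x,x')$ consists of the items outside $\mathcal V$ whose widths lie in $(W-x',W-x]$. A subset of a window is *regular* if it takes from each profit class the $c$ items of smallest height, for some $c\in\{0\}\cup\{\lceil(1+\epsilon)^j\rceil:j\ge0\}$. Here $c$ may depend on the class. A class with profit $\pi$ contributes the value $\lfloor c\pi/\nu\rfloor$.

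Let $\Phi(x,x',q)$ be the minimum total height of a regular subset of the window $(x,x')$ with value at least $q$, or $\infty$ if there is none. A knapsack dynamic program over the $\kappa$ profit classes computes $\Phi$ and the corresponding subset in polylogarithmic time.

For any item set $S$, round the number of its items in each profit class down to an allowed $c$, and let $q(S)$ be the resulting value. The following properties are immediate.

- **(B1)** $q(S)$ is monotone in $S$, and $\nu\,q(S)\ge(1-\epsilon)p(S)-\kappa\nu$.
- **(B2)** If $S$ is contained in the window $(x,x')$, then $\Phi(x,x',q(S))\le h(S)$.
- **(B3)** $\Phi(x,x',q)$ is non-increasing in $x'$ and non-decreasing in $q$.

#### 2.2.3 Structuring the posts

The next lemma is used only in the analysis. It shows that we can give up the exact widths of all but constantly many posts at a time.

**Lemma 6.** We can label the posts as *deleted*, *tight* or *loose*, and run the following process. Scan the posts in the order $\prec$. Push each tight post onto a stack, and after each deleted post pop some posts from the stack. The labels and pops can be chosen such that:

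- **(a)** The deleted posts have profit at most $2\epsilon\,p(V)$.
- **(b)** Each rank contains fewer than $m$ tight posts.
- **(c)** Every tight post has a larger rank than all posts popped before it is scanned.
- **(d)** The stack never holds more than $\Lambda$ posts.
- **(e)** At all times, the total width of the scanned loose posts and the popped posts is at most $1/\gamma$ times the total width of the scanned deleted posts.

*Proof.* The *level* of a post $v$ is the length of a longest subsequence of $V$ that ends in $v$ and has non-increasing ranks. We use three facts.

1. Within one level, ranks strictly increase.
2. A post of level larger than $\ell$ is preceded by a post of level $\ell$ with at least the same rank.
3. Posts with distinct ranks, all at most $\rho$, have total width at most four times the width of any post of rank $\rho$.

Choose $r\in[m]$ such that the levels congruent to $r$ modulo $m$ have the least profit, and delete these levels. In each level $\ell<r$, number the posts consecutively and delete the least profitable residue class modulo $m$. This gives (a).

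During the scan, let $\rho^*$ be the largest rank of a deleted post seen so far, initially $-1$. A post that is not deleted is tight if its level is below $r$ and its rank exceeds $\rho^*$ when it is scanned. Otherwise it is loose. After each deleted post, we pop as long as the top of the stack has rank at most $\rho^*$. Now (b) follows from fact 1, and (c) is immediate.

For (e), let $D$ be the total width of the deleted posts scanned so far. Consider a level $\ell>r$ that is not deleted, and the largest deleted level $\ell_0<\ell$. By facts 1–3, the scanned posts of level $\ell$ have at most four times the total width of the scanned posts of level $\ell_0$. Each $\ell_0$ is used by $m-1$ levels, so these levels contribute at most $4mD$. All other posts counted in (e) have level below $r$ and rank at most $\rho^*$. By facts 1 and 3, they contribute at most $4D$ per level. The total is at most $8mD=D/\gamma$.

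For (d), suppose that $v$ lies directly below $v'$ on the stack. When $v'$ was pushed, $v$ was on top, so its rank exceeded $\rho^*$. Hence no deleted post whose level is at most that of $v$ lies between $v$ and $v'$ in the order $\prec$. Indeed, by facts 1 and 2, such a post would have a larger rank than $v$.

Now consider a contiguous part of the stack in which all levels are at least $\ell$, where $\ell<r$. No deleted post of level $\ell$ lies between its first and its last post. So it contains at most $m-1$ posts of level $\ell$. These cut it into at most $m$ parts in which all levels are at least $\ell+1$. By induction, it has fewer than $m^{r-\ell}$ posts. Taking $\ell=1$ gives (d). ∎

#### 2.2.4 The dynamic program

A *state* represents a partial packing. Its posts hang from the top within the $x$-range $[0,x]$. Its beams are wider than $W-x$ and are stacked in the bottom right corner. The state consists of:

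- the number $t<M$ of moves made so far;
- a stack of at most $\Lambda$ posts, each with an *allotted width*;
- a number $R\in\{0\}\cup\{\lfloor(1+\eta)^j\rfloor:j\ge0\}$, such that $x$ equals $R$ plus the allotted widths on the stack;
- the last group $g$ that was used;
- the largest rank $k$ of a non-singleton post that has been popped;
- the value $q\le 2P/\nu$ collected so far;
- the total height $y$ of the beams.

The *key* of a state consists of all entries except $y$. We process the states by increasing $t$. For each key we store only one state, with minimum $y$, and a pointer to its predecessor. Initially the stack is empty, no group has been used, $k=-1$, and all other numbers are 0.

To *round* $R$ means to raise it to the next allowed number. This increases it by a factor of at most $1+\eta$. There are three kinds of moves, and we try all choices in each.

**Pop.** Remove some entries from the top of the stack. Add their allotted widths to $R$, round $R$, and update $k$.

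**Group.** Choose a group that comes after $g$ in $\prec$. Either add its width to $R$ and round $R$, or, if it is a singleton, push it with its own width as the allotted width.

**Search.** Choose a post class of rank larger than $k$, a value $q^\circ$, and a number $j\in[m]$. Call an integer $z\le W-x$ *admissible* if the class contains a *witness*. This is a non-singleton item $v$, neither on the stack nor excluded, with

$$w_v\le z\qquad\text{and}\qquad h_v+y+\Phi(x,x+z,q^\circ)\le H .$$

By (B3), admissibility is monotone in $z$. So binary search finds the smallest admissible $z$ and a witness, if they exist. Run this search $j$ times, each time excluding the witnesses of the previous runs. Push the last witness, with the last $z$ as its allotted width.

Each move raises $x$ to some $x'$, and new posts are hung within $[x,x']$. To complete the move, we choose a value $q'$ and add the beams that define $\Phi(x,x',q')$. This gives $y'=y+\Phi(x,x',q')$. We increase $q$ by $q'+\lfloor p/\nu\rfloor$, where $p$ is the profit of the new posts. We discard the move if $x'>W$, if $y'>H$, if a new post is taller than $H-y'$, or if one of the bounds in the definition of a state is violated.

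We *finish* every stored state in two ways.

1. For each value $q'$ with $y+\Phi(x,W,q')\le H$, add the corresponding beams.
2. Apply Lemma 5 to the free rectangle $(W-x)\times(H-y)$ and the items outside $\mathcal V$.

The *score* of a result is $\nu$ times its collected value, plus the profit of its core. We return the result with the largest score.

**Lemma 7.** The dynamic program runs in polylogarithmic time. Every result gives a feasible packing whose profit is at least $1-\epsilon$ times its score.

*Proof.* For a fixed stack there are polylogarithmically many keys. Each stored state has polylogarithmically many moves, and each move takes polylogarithmic time. Every stack of length $j+1$ that occurs is created by a push from a stored state whose stack is its prefix of length $j$. By induction on $j\le\Lambda$, only polylogarithmically many stacks occur. This bounds the running time.

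A post added in a move lies within $[0,x']$ and above height $y'$. All beams chosen up to this move lie below height $y'$. All later beams have width at most $W-x'$, so they lie to the right of $x'$. Hence nothing overlaps.

It remains to consider items that are used twice. Different moves take beams from disjoint windows. Core items have width at most $W-x$, so they are not beams. Posts come from $\mathcal V$, and all other items do not. Each group is used at most once.

A searched post is not found again, since it is either on the stack or has rank at most $k$. For the same reason, all searched posts of one rank are on the stack at the same time, so there are at most $\Lambda$ of them. The only possible repetition is a searched post that also belongs to a used bundle. We remove it from the bundle. Each bundle has at least $m\Lambda$ items of equal profit, so it loses at most an $\epsilon$-fraction of its profit. ∎

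**Lemma 8.** For the correct guesses, some result has score at least $p(V\cup B\cup C)-O(\epsilon)\mathrm{OPT}$.

*Proof.* Label the posts as in Lemma 6. In each post class, remove the tight singletons and apply Lemma 4 to the set of loose posts. Call the resulting groups *chosen*. Their total profit is at least $1/(1+4\epsilon)$ times that of the loose posts.

Scan the posts and the chosen groups together in the order $\prec$, with the post first in case of a tie. We imitate the process of Lemma 6 as follows.

| Event | Move |
|---|---|
| tight singleton | Group, with a push |
| other tight post | Search |
| chosen group | Group, adding to $R$ |
| pops after a deleted post | Pop |

By Lemma 6(b), this takes fewer than $M$ moves. We show that after each move, some stored state satisfies the following invariants.

1. Its stack corresponds entry by entry to the stack of the process. Each entry has the same post class as the corresponding tight post, and its allotted width is at most the width of that post. No entry is a tight post that has not been scanned yet. The entry $g$ is the last group used in the imitation, and $k$ is at most the largest rank popped by the process.
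2. $R$ is at most $(1+\eta)^t$ times the total width of the scanned chosen groups and the popped posts.
3. $y\le Y(x)$.
4. $\nu q\ge(1-\epsilon)\,p(\{b\in B:w_b>W-x\})+p^*-t(\kappa+1)\nu$, where $p^*$ is the profit of the scanned tight posts and chosen groups.

The invariants involve only the key and an upper bound on $y$. So they survive when a state is replaced by the stored state with the same key. The bound on the stack holds by Lemma 6(d). The bound on $q$ holds since $(1-\epsilon)\nu q\le\mathrm{OPT}$ by the proof of Lemma 7.

Let $v$ be the last scanned post. We claim that invariants 1 and 2 imply

$$x\le X(v). \tag{2}$$

By Lemma 4, the scanned chosen groups have total width at most $1+\gamma/4$ times that of the scanned loose posts. Also $(1+\eta)^M(1+\gamma/4)\le1+\gamma$. So $R\le(1+\gamma)L$, where $L$ is the total width of the scanned loose posts and the popped posts. By Lemma 6(e), $\gamma L$ is at most the total width of the scanned deleted posts. Adding the widths on the stack gives (2).

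*Pop and Group moves.* Invariants 1 and 2 are clearly preserved, so $x'\le X(v)\le W$. Let $S$ be the set of beams of $B$ in the window $(x,x')$, and choose $q'=q(S)$. By (B2),

$$y'\le Y(x)+h(S)=Y(x')\le Y(X(v)).$$

This gives invariant 3, and (B1) gives invariant 4. A new post is no taller than $v$, so it fits by (F1).

*Search moves.* Let $v$ be the tight post. Its class may be chosen, by Lemma 6(c). Applying (2) to the previous state gives $x+w_v\le X(v)$. Let $S^\circ$ be the set of beams of $B$ in the window $(x,x+w_v)$, and choose $q^\circ=q(S^\circ)$. By (B2) and (F1),

$$h_v+y+\Phi(x,x+w_v,q^\circ)\le h_v+Y(x+w_v)\le H .$$

By invariant 1, $v$ is not on the stack. So as long as $v$ is not excluded, the search succeeds and returns some $z\le w_v$.

Fewer than $m$ tight posts of this class come after $v$. Hence, within $m$ runs, the search finds a witness that is not one of them. Let $v'$ be the first such witness and $z$ its allotted width. Up to this run, $v$ has not been excluded, so $z\le w_v$. Pushing $v'$ preserves invariants 1 and 2.

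Let $S\subseteq S^\circ$ be the set of beams of $B$ in the window $(x,x+z)$, and choose $q'=q(S)\le q^\circ$. By (B3), $\Phi(x,x+z,q')\le\Phi(x,x+z,q^\circ)$, so $v'$ fits. Invariants 3 and 4 follow from (B2) and (B1) as before.

*Finishing.* Consider the state at the end of the scan. We have $x\le w(V)$. Let $B'$ be the set of beams of width at most $W-x$, so that $h(B')=h(B)-Y(x)$.

If $C=\emptyset$, we finish in the first way with $q'=q(B')$. The total height is at most $h(B)\le H$.

If $C\ne\emptyset$, stack $B'$ below the packing of $C$ from (F3). This packs $B'\cup C$ into width $W-x$ and height at most

$$(1-\delta)H-Y(x)\le(1-\delta)(H-Y(x))\le(1-\delta)(H-y).$$

So Lemma 5 finds a core with profit at least $(1-O(\epsilon))p(B'\cup C)$.

In both cases, the additive losses sum to at most $M(\kappa+1)\nu=\epsilon P$. All other losses are $O(\epsilon)$-fractions of the profit of the frame. ∎

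**Theorem 9.** For every constant $\epsilon>0$, there is a deterministic algorithm that computes a packing with profit at least (1) in time $n(\log n)^{O_\epsilon(1)}+(\log nN)^{O_\epsilon(1)}$. In particular, there is a $(5/3+\epsilon)$-approximation algorithm with this running time. For unit profits, there is a polynomial-time $(4/3+\epsilon)$-approximation algorithm.

*Proof.* Insert all items into the data structure of Lemma 1, with $s=4\cdot100^m\ge 2/\delta$. Run the dynamic program for each of the polylogarithmically many guesses. Lemmas 3, 7 and 8 give (1) after rescaling $\epsilon$. Listing and placing the selected items takes time $(\log n)^{O_\epsilon(1)}$ per item, plus a polylogarithmic term.

For unit profits, (1) gives the ratio $4/3+O(\epsilon)$ if $\mathrm{OPT}\ge1/\epsilon$. Otherwise, we find an optimal solution by enumeration. ∎

### 2.3 Dynamic algorithm

Let $n$ now be an upper bound on the number of stored items.

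**Theorem 10.** For every constant $\epsilon>0$, there is a deterministic data structure that inserts and deletes items in worst-case time $(\log n)^{O_\epsilon(1)}$. For every knapsack $W\times H$ given at query time, it defines a solution $\mathrm{ALG}$ with profit at least (1), and it can:

1. return a number between (1) and $p(\mathrm{ALG})$ in polylogarithmic time;
2. decide whether a given item is in $\mathrm{ALG}$ in polylogarithmic time;
3. output the packing of $\mathrm{ALG}$ in time $|\mathrm{ALG}|(\log n)^{O_\epsilon(1)}+(\log nN)^{O_\epsilon(1)}$.

*Proof.* We maintain only the data structure of Lemma 1, which does not depend on $W$ and $H$. Each query runs the computation of Section 2.2, with $\epsilon$ rescaled. For the first operation, we return $1-\epsilon$ times the best score.

The computed solution is a union of polylogarithmically many sets, each consisting of the first few items of a range by width or height. This gives the other two operations. The computation is deterministic, so all queries for the same knapsack between two updates refer to the same solution. ∎

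## 3 Rotations

With rotations and unit profits, the core alone is enough for an asymptotic approximation scheme.

**Theorem 11.** Suppose that the knapsack is a square, all profits are 1, and items may be rotated by 90 degrees. For every constant $\epsilon>0$, we can pack $(1-\epsilon)\mathrm{OPT}-O_\epsilon(1)$ items within the time bounds of Theorems 9 and 10.

*Proof.* We use the resource contraction lemma of Kar, Khan and Wiese [13]. It gives constants $d_\epsilon$ and $\mu_\epsilon>0$ such that, in this setting, at least $(1-\epsilon)\mathrm{OPT}-d_\epsilon$ items can be packed into $W\times(1-\mu_\epsilon)W$. Apply Lemma 5 with $\delta=\mu_\epsilon$ to all items and the whole knapsack, and rescale $\epsilon$. ∎

## 4 A lower bound

In 3SUM, we are given three sets $A_1,A_2,A_3$ of $n$ polynomially bounded integers each. We ask whether $b-a\in A_3$ for some $a\in A_1$ and $b\in A_2$. The conjecture that this needs essentially quadratic time was recently refuted [2], but the fastest known algorithms still take time about $n^{1.92}$ [15].

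Like the reductions in [9, 13], ours encodes numbers as small perturbations of side lengths.

**Theorem 12.** Let $\alpha<4/3$. Suppose that a data structure for $4n$ items with unit profits and polynomially bounded side lengths can be built in time $T_p$. Suppose that, given $W$ and $H$, it returns a number in $[\mathrm{OPT}/\alpha,\mathrm{OPT}]$ in time $T_q$. Then 3SUM can be solved in time $O(n+T_p+nT_q)$.

*Proof.* Let all input numbers lie in $[-U,U]$, and put $Z=5U$. For each $a\in A_1$, create two *horizontal* items of size $(3Z-a)\times(2Z+a)$. For each $b\in A_2$, create two *vertical* items of size $(2Z+b)\times(3Z-b)$. For each $s\in A_3$, query the knapsack with $W=5Z+s$ and $H=5Z-s$.

We claim that four items fit if and only if $b-a=s$ for some $a\in A_1$ and $b\in A_2$. This proves the theorem, since the answer to the query exceeds 3 exactly if $\mathrm{OPT}\ge4$.

Suppose that $b-a=s$. Put the two items for $a$ into the bottom left and top right corners, and the two items for $b$ into the other corners. The two widths add up to $W$, and the two heights add up to $H$. Also $2(2Z+a)\le H$ and $2(2Z+b)\le W$. So this pinwheel is a feasible packing.

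Conversely, suppose that four items fit. Any two horizontal items are too wide to lie side by side, so their $y$-projections are disjoint. Hence at most two of them fit. Likewise, vertical items have disjoint $x$-projections, and at most two fit. So there are two items of each kind.

Each of the four horizontal–vertical pairs is separated in $x$ or in $y$. Fix one such direction for each pair. For a pair with numbers $a$ and $b$, separation in $x$ implies $b-a\le s$, and separation in $y$ implies $b-a\ge s$.

A horizontal item is separated in $x$ from at most one vertical item, since otherwise we would need width at least $7Z-3U>W$. Similarly, a vertical item is separated in $y$ from at most one horizontal item. Hence exactly two pairs use each direction, and each direction forms a perfect matching.

The sum of $b-a$ is the same over both matchings. It is at most $2s$ over one and at least $2s$ over the other. So $b-a=s$ holds for every pair. ∎

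The optimum in these instances has at most four items. Thus the theorem does not rule out a ratio below $4/3$ when $p_{\max}$ is small compared with $\mathrm{OPT}$.

## A Details of Section 2: packing the core

We use two published results. A *container* is a rectangle of one of three kinds. In a *stack*, the items lie on top of each other. In a *row*, they lie side by side. In an *area container*, each item's width and height are at most $\epsilon$ times those of the container.

- **Resource augmentation lemma** [7]. Let $0<\xi\le\epsilon$. If a set of items can be packed into $a\times b$, then a subset with a $(1-O(\xi))$-fraction of its profit can be packed into $O_\xi(1)$ disjoint containers inside $a\times(1+\xi)b$.
- **NFDH for small items** [5, 7]. Suppose that each item's width and height are at most $\zeta$ times those of a box, and that their total area is at most a $(1-2\zeta)$-fraction of the box. Then NFDH packs all of them into the box.

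*Proof of Lemma 5.* Let $\xi=\min\{\epsilon,\delta/8\}$, and fix a packing of $C'$ into $a\times(1-\delta)b$. We treat the case with rotations. Without rotations, simply omit the rotated orientation.

**Types.** A *class* consists of the items of $U$ that share the profit class, the width rounded up to a power of $1+\xi$, and the height rounded up in the same way. Stretch the packing vertically by the factor $1+\xi$. Then every item has room for its rounded vertical extent.

Sort each class once by width and once by height. Cut both lists into groups, where a group that starts after position $c$ has $\max\{1,\lfloor\epsilon c\rfloor\}$ items; the last group may be smaller. A *type* consists of the items of a class that share both groups. There are polylogarithmically many types, and each is a range.

We treat an upright item as having its rounded height and the largest width in its width group. We treat a rotated item symmetrically.

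Suppose that $C'$ uses $c$ items of a class. Let $S_1$ be the upright ones and $S_2$ the rotated ones. If an unused item precedes an item of $S_1$ in the width list, exchange the two. Do the same for $S_2$ and the height list. Each exchange decreases the sum of the relevant positions, so the process ends. Afterwards, $S_1$ lies within the first $c$ positions of the width list.

Drop the last $\lfloor\epsilon c\rfloor$ items of $S_1$. Move each remaining item to the place of the item that came $\lfloor\epsilon c\rfloor$ later in $S_1$. There it fits with its enlarged width. Treat $S_2$ likewise. This gives a packing of the enlarged items with profit at least $(1-2\epsilon)p(C')$.

**Containers.** Apply the resource augmentation lemma to this packing. We obtain $O_{\epsilon,\delta}(1)$ containers within height $(1+\xi)^2(1-\delta)b\le(1-\delta/2)b$. We now make their widths guessable.

- *Stacks.* Shrink the stack to the width of its widest item, which is the width of a type.
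- *Rows.* Sort the items by non-increasing width. Delete those in positions $r,r+m,r+2m,\dots$, for the least profitable choice of $r\in[m]$. Give each of the first $r-1$ items its own container, with the width of its type. Let $\sigma$ be the total width of the items in positions $r$ and later. The deleted items have total width at least $\epsilon\sigma$. So the rest fits into a row whose width is $\sigma$ rounded down to a power of $1+\epsilon$.
- *Area containers.* Round the width down to a power of $1+\epsilon$. Each item's sides are now at most $2\epsilon$ times those of the container. Keep items in order of decreasing profit per area, as long as they fill at most a $(1-4\epsilon)$-fraction of the container. Each item had at most an $\epsilon^2$-fraction of the original area, so we lose an $O(\epsilon)$-fraction of the profit.

Let $f=O_{\epsilon,\delta}(1)$ be the resulting number of containers. Round their heights up to multiples of $\delta b/(2f)$, keeping their $x$-coordinates and vertical order. They still fit into height $b$.

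Each container now has polylogarithmically many possible sizes. We guess the kinds and sizes of all containers. We test in constant time whether they fit into $a\times b$, by enumerating their relative positions.

**Assignment.** As in [4], we assign the items through an integer program. It has a variable for each type, orientation and container such that the item is allowed there. This means that it fits into the stack or row, or that its sides are at most $2\epsilon$ times those of the area container.

Each container has one capacity constraint: on the total height for a stack, on the total width for a row, and on the total area for an area container. In the last case, the capacity is a $(1-4\epsilon)$-fraction of the container. Each type has one constraint that bounds its use by its cardinality. Every integral solution can be packed, using NFDH in the area containers.

Guess the type, orientation and container of the $2fm$ most profitable items of the packing above, or of all its items if there are fewer. Forbid all further items that are more profitable than the least profitable guessed item. Compute an optimal vertex of the remaining linear program, which has polylogarithmic size.

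Suppose that this vertex has $F$ fractional variables. They are determined by $F$ linearly independent tight constraints. A tight type constraint has an integral right-hand side, so it contains either no fractional variable or at least two. Different type constraints have disjoint variables. Hence $F\le f+F/2$, that is, $F\le2f$. Rounding down loses at most an $\epsilon$-fraction of the profit of the guessed items.

The implicit packing records how many items of each type go into each container, and in which orientation. We use the first items of each type by width. ∎

## B Details of the data structure

*Proof of Lemma 1.* Any $s$ distinct bit strings are distinguished by some set of at most $s-1$ positions. This follows by induction: a new string agrees with at most one earlier string on the positions chosen so far, and one more position separates these two.

Our family contains, for every set of at most $s-1$ bit positions of the identifiers, every coloring that depends only on these bits. It has $(\log n)^{O_s(1)}$ members and the required extension property.

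For each coloring and each color, we store the items of that color as points (profit, width, height) in a dynamic range tree [14]. The tree maintains cardinalities, total widths and total heights, with worst-case time $(\log n)^{O(1)}$ per update and query. Every range is a disjoint union of constantly many boxes in these trees.

We also keep all items in balanced search trees sorted by profit, by width and by height. To find the $j$-th item of a range, we search the appropriate tree with one counting query per step. ∎
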